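\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{que}[prop]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\flux}{flux}

\title[Anisotropic minimal surfaces in flat tori]{Anisotropic minimal surfaces of every genus in flat three-tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Traizet proved that every flat three-torus contains embedded minimal surfaces of every genus $g\ge3$. When area is replaced by an orientation-dependent surface energy, the holomorphic data and the symmetries behind such constructions are lost, and min-max methods do not prescribe the genus. We show that the conclusion nevertheless holds for every smooth translation-invariant elliptic integrand, even or not: every flat three-torus contains embedded anisotropic minimal surfaces of every genus $g\ge3$ and arbitrarily large area. No other genus occurs, apart from flat subtori. The proof rests on the fact that the Euler--Lagrange equation is linear in the variable given by the normal. This allows us to solve it on necks of arbitrary shape, and to attach these necks to flat sheets by a Legendre transform.
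\end{abstract}

\maketitle

\section{Introduction}

This paper is about periodic equilibrium interfaces whose energy per unit area depends on their orientation, as it does in a crystal. The energy of an oriented surface $\Sigma$ with unit normal $\nu$ is
\begin{equation}\label{eq:energy}
\int_\Sigma F(\nu)\,dA .
\end{equation}
We call $F$ an \emph{elliptic integrand} if it is smooth, positive and positively $1$-homogeneous on $\R^3\setminus\{0\}$, and if $D^2F(\nu)$ is positive definite on $\nu^\perp$ for every $\nu\in S^2$. We do not require $F$ to be even, so the two sides of the interface may play different roles. Critical points of \eqref{eq:energy} are called \emph{$F$-minimal}. They are the solutions of
\begin{equation}\label{eq:EL}
H_F:=\tr\big(D^2F(\nu)\circ d\nu\big)=0 .
\end{equation}
The choice $F(\nu)=|\nu|$ gives classical minimal surfaces.

Since \eqref{eq:EL} is invariant under translations, it makes sense in a flat torus $\R^3/\Lambda$. Flat subtori are solutions for every $F$. The interesting solutions are those of higher genus, which lift to triply periodic surfaces such as the ones found by Schwarz. The basic existence problem is the following.

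\begin{que}\label{que}
Given an elliptic integrand $F$ and a lattice $\Lambda$, which integers are the genus of a closed, connected, oriented $F$-minimal surface embedded in $\R^3/\Lambda$? Does the genus bound the area?
\end{que}

For the area functional the answer is known. For a general integrand we are not aware of any earlier proof that even one non-flat example exists. We answer Question \ref{que} for all $F$ and all $\Lambda$.

\subsection{Previous results on periodic and anisotropic surfaces}

Meeks \cite{Meeks} developed the general theory of triply periodic minimal surfaces, and constructed a five-parameter family of embedded examples of genus three. Traizet \cite{T08} proved that every flat three-torus contains embedded minimal surfaces of every genus $g\ge3$, with arbitrarily large area. His surfaces consist of nearly parallel planes joined by small catenoidal necks, whose positions solve a system of balancing equations. Both works rely on the Weierstrass representation by holomorphic data.

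For general integrands, closed solutions have been obtained by min-max. De Philippis and De Rosa \cite{DD}, and then De Philippis, De Rosa and Li \cite{DDL}, proved that every closed three-manifold contains a smooth closed $F$-minimal surface. De Rosa, Halavati and Wang \cite{DHW} added an upper bound on the genus, under an ellipticity or pinching condition. These theorems assume that $F$ is even. In a flat torus their conclusion is compatible with the surface being a flat subtorus.

Explicit solutions are known mainly when $F$ has a special form. This is the case for the catenoids, Delaunay surfaces and helicoids of \cite{KP,KuP}. The discussion in \cite{Yang} points out that the known constructions do not provide catenoids for an arbitrary integrand and axis. On the side of compactness, White \cite{White} proved curvature estimates for embedded $F$-minimal surfaces with bounded genus and bounded area.

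\subsection{Sheets, necks and the Legendre transform}

Our main result, Theorem \ref{thm:main}, is that every genus $g\ge3$ occurs with arbitrarily large area, whatever $F$ and $\Lambda$ are. Proposition \ref{prop:low} shows that the remaining closed solutions are flat.

The geometric picture is Traizet's. We view the torus as a thin slab over a large rational plane. In the slab we place two nearly flat sheets with opposite normals. They are joined by one neck on one side and by $g-2$ necks on the other. As in Kapouleas's gluing constructions \cite{Kap90,Kap17}, the sheets are modelled on sums of Green functions, and a balancing formula removes the last obstruction.

The anisotropy raises three difficulties. The first is that there is no explicit catenoid to perturb. We describe each neck by its support function, which solves a \emph{linear} equation on the sphere. The operator is the one Hilbert used to prove Minkowski's inequality, and its spectral properties give both solvability and embeddedness. The second is that necks and sheets are then described in Legendre-dual variables. We match them by applying the maximum principle once in each variable. The third is that, if $F$ is not even, the two sheets carry different conformal structures, so the balancing equations are not holomorphic. We solve them by a degree argument, after a suitable choice of the rational plane.

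Two remarks are in order. Our theorem shows that, in a flat torus, the area bound in \cite{White} is not a consequence of the genus bound, for any integrand. Also, for $F(\nu)=|\nu|$ the statement is Traizet's, and what is new here is its validity for all integrands.

\section{Euler--Lagrange equation and support functions}

All surfaces are smooth and oriented.

\begin{thm}\label{thm:main}
Let $F$ be an elliptic integrand, $\Lambda\subset\R^3$ a lattice and $g\ge3$ an integer. Then $\R^3/\Lambda$ contains a sequence of closed, connected, embedded $F$-minimal surfaces of genus $g$ whose areas tend to infinity.
\end{thm}

The range of $g$ cannot be enlarged:

\begin{prop}\label{prop:low}
A closed connected $F$-minimal surface immersed in $\R^3/\Lambda$ either covers a flat subtorus or has genus at least $3$.
\end{prop}

We use the following local structure theorem \cite{HW,Cheng}. Consider a solution of a linear second-order elliptic equation with smooth coefficients on a connected surface, and assume it is not identically zero. Then each of its zeros has a finite order $s$. The leading Taylor term there is harmonic in suitable linear coordinates, and the nodal set near the zero consists of $2s$ arcs issuing from it.

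\begin{proof}[Proof of Proposition \ref{prop:low}]
By \eqref{eq:EL}, $\det d\nu\le0$, with equality only where $d\nu=0$. If the surface is not flat, the Gauss--Bonnet formula gives $g\ge2$, and the Gauss map has degree $1-g$. Near any point, write the surface as a graph over its tangent plane. The graph function vanishes to a finite order $s\ge2$, so the point is isolated in its fibre of the Gauss map, with local degree $1-s\le-1$. If $g=2$, every fibre is therefore a single point. The Gauss map is then a homeomorphism onto $S^2$, which is absurd.
\end{proof}

Functions on $S^2$ will always be extended $1$-homogeneously. We write $M:N=\tr(M^TN)$ and set
\[
Lh:=\cof(D^2F):D^2h ,
\]
where both Hessians are restricted to $\nu^\perp$. If $D^2h$ is invertible on $\nu^\perp$, then $\nu\mapsto Dh(\nu)$ is an immersion with normal $\nu$, and $d\nu=(D^2h)^{-1}$. Hence
\begin{equation}\label{eq:HL}
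H_F=\frac{Lh}{\det D^2h},\qquad dA=|\det D^2h|\,d\nu .
\end{equation}
In particular, this immersion is $F$-minimal if and only if $Lh=0$.

For a sign $\sigma\in\{+,-\}$ and $p\in\R^2$, let
\[
f_\sigma(p)=F(-\sigma p,\sigma),\qquad h_\sigma(p)=\sigma h(-\sigma p,\sigma).
\]
We refer to $p$ as the chart $\sigma$. It covers the hemisphere around $\sigma e_3$. In this chart,
\begin{equation}\label{eq:chart}
Dh=(-\nabla h_\sigma,\;h_\sigma-p\cdot\nabla h_\sigma),\qquad
\int\varphi\,Lh\,d\nu=\int\varphi_\sigma\,\cof D^2f_\sigma:D^2h_\sigma\,dp,
\end{equation}
the latter for $\varphi$ supported in the hemisphere. A linear function $\varphi=Y\cdot\nu$ becomes $\varphi_\sigma=Y_3-p\cdot Y'$ in both charts, where $Y'=(Y_1,Y_2)$. The graph of a function $u$, oriented so that $\sigma\nu_3>0$, is $F$-minimal if and only if $\dv\nabla f_\sigma(\nabla u)=0$.

The operator $L$ is elliptic and symmetric on $L^2(S^2)$. Let $Q(\varphi)=\int\varphi L\varphi$, extended to $H^1(S^2)$. Hilbert's theorem \cite[Ch.~XIX]{Hilbert}, \cite[Sec.~1.3]{KM} states that
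\begin{equation}\label{eq:Hilbert}
\int\varphi\,LF=0\ \Longrightarrow\ Q(\varphi)\le0,\quad\text{with equality only if $\varphi$ is linear.}
\end{equation}
Thus the kernel of $L$ consists of the linear functions, and $Lh=\mu$ is solvable if and only if $\int\mu\,\nu\,d\nu=0$. Moreover
\begin{equation}\label{eq:CZ}
\|h\|_{C^{0,2/3}}\le C\|h\|_{W^{2,3/2}}\le C'\Big(\|Lh\|_{L^{3/2}}+\Big|\int h\,\nu\,d\nu\Big|\Big).
\end{equation}
Since the kernel does not depend on $F$, the usual compactness argument shows that $C'$ is uniform along a smoothly convergent sequence of elliptic integrands with elliptic limit.

The next lemma replaces the explicit formula for the catenoid. The count of nodal domains follows Cheng \cite{Cheng}.

\begin{lem}\label{lem:cat}
Let $Lh=0$ on $S^2\setminus\{\pm e_3\}$, and assume that $h\to+\infty$ at both poles or $h\to-\infty$ at both poles. Then $\det D^2h<0$ and $Dh$ is injective.
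\end{lem}

\begin{proof}
Fix $X\in\R^3$ and set $\varphi=h-X\cdot\nu$. The nodal set of $\varphi$ stays away from the poles, so it is a finite graph in $S^2$.

We claim that at most one component of its complement contains no pole. Suppose that $\Omega_1,\Omega_2$ are two such components. Integration by parts shows that $Q$ vanishes on the span of $\varphi\mathbf 1_{\Omega_1}$ and $\varphi\mathbf 1_{\Omega_2}$. Some nonzero element of this span is orthogonal to $LF$, hence linear by \eqref{eq:Hilbert}. But it vanishes near the poles, a contradiction. So the complement has at most three components.

If the nodal set is not empty, Euler's formula shows that its complement has at least $2+\sum(s_i-1)$ components, where the $s_i$ are the orders of the singular zeros. Therefore $\sum(s_i-1)\le1$.

If $Dh(\nu)=X$, then $\varphi$ vanishes to order at least two at $\nu$. Hence $X$ has at most one preimage, and at that preimage the order is exactly two, that is, $D^2h\ne0$. Together with $Lh=0$, this gives $\det D^2h<0$.
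\end{proof}

\section{Balancing equations and their degree}

Fix $m=g-2\ge1$ and two positive definite $2\times2$ matrices $A_\pm$. Write $|y|_A=(y\cdot Ay)^{1/2}$ and
\begin{equation}\label{eq:Gamma}
\kappa_\sigma=\frac1{2\pi\sqrt{\det A_\sigma}},\qquad
\Gamma_\sigma(y)=\kappa_\sigma\log|y|_{A_\sigma^{-1}},\qquad
\Gamma^*_\sigma(w)=\kappa_\sigma\log|w|_{A_\sigma}.
\end{equation}
These are fundamental solutions of $A_\sigma:D^2$ and of $\cof A_\sigma:D^2$, respectively. We assume that
\begin{equation}\label{eq:nonres}
(m+1)\kappa_+>(m-1)\kappa_-\quad\text{and}\quad(m+1)\kappa_->(m-1)\kappa_+ .
\end{equation}
For $a>0$, let $G^a_\sigma$ be the zero-mean solution of $A_\sigma:D^2G=\delta_0-a^{-2}$ on $\R^2/a\Z^2$. It is even, and $G^a_\sigma(x)=G^1_\sigma(x/a)$. For $q=(q_1,\dots,q_m)\in(\R^2)^m$ we define $\Phi^a=(\Phi^a_1,\dots,\Phi^a_m)$ by
\begin{equation}\label{eq:Phi}
\Phi^a_j(q)=m\nabla G^a_+(q_j)+m\nabla G^a_-(q_j-e_1)-\sum_{i\ne j}\nabla(G^a_++G^a_-)(q_j-q_i).
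\end{equation}

\begin{lem}\label{lem:degree}
Under \eqref{eq:nonres} there are an integer $k\ge1$ and a bounded open set $\cO\subset(\R^2)^m$ with the following properties. For $q\in\overline\cO$, the points $0,e_1,q_1,\dots,q_m$ are distinct modulo $k\Z^2$. The map $\Phi^k$ has no zero on $\partial\cO$, and $\deg(\Phi^k,\cO,0)\ne0$.
\end{lem}

\begin{proof}
Let $\Phi^\infty$ be given by \eqref{eq:Phi} with $\Gamma_\sigma$ in place of $G^a_\sigma$. It is defined on the set $\mathcal C$ of $m$-tuples of distinct points of $\R^2\setminus\{0,e_1\}$. As $k\to\infty$, $\Phi^k\to\Phi^\infty$ locally uniformly on $\mathcal C$. So it suffices to find $\cO\Subset\mathcal C$ on which $\Phi^\infty$ has nonzero degree.

Deform $A_\pm$ to the identity through the powers $A_\pm^\tau$, $0\le\tau\le1$. This preserves \eqref{eq:nonres}. We claim that the zeros of $\Phi^\infty$ stay in a compact subset of $\mathcal C$. Take a sequence of zeros, and pass to a subsequence along which $\tau$ converges and each $q_j$ converges or tends to infinity. We use the identity $y\cdot\nabla\Gamma_\sigma(y)=\kappa_\sigma$, and we put $\kappa=\kappa_++\kappa_-$ for the limiting value of $\tau$.

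Suppose that exactly $s\ge1$ points tend to infinity. Summing $q_j\cdot\Phi^\infty_j=0$ over these points and passing to the limit gives
\[
0=\kappa\Big(ms-\frac{s(s-1)}2-s(m-s)\Big)=\kappa\,\frac{s(s+1)}2,
\]
which is false. So all points converge. Suppose that exactly $s\ge1$ of them converge to $z$, and sum $(q_j-z)\cdot\Phi_j^\infty=0$ over those. If $z\notin\{0,e_1\}$ we get $s(s-1)=0$, so $s=1$. If $z=0$ we get $m\kappa_+=\kappa(s-1)/2$, and if $z=e_1$ we get $m\kappa_-=\kappa(s-1)/2$. Both contradict \eqref{eq:nonres}, because $s\le m$. This proves the claim. Choose an open set $\cO\Subset\mathcal C$ containing all these zeros.

It remains to treat $A_\pm=I$. In complex notation, $2\pi\Phi^\infty_j$ is then the conjugate of
\[
\frac m{q_j}+\frac m{q_j-1}-\sum_{i\ne j}\frac2{q_j-q_i}.
\]
This holomorphic map has a compact zero set. The zero set is therefore finite, and each zero has positive index. So we only need to exhibit one zero.

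We use a configuration known from \cite{T02}. The polynomial $P(z)=z^{m+1}-(z-1)^{m+1}$ has degree $m$. Its roots are $1/(1-\zeta)$, with $\zeta^{m+1}=1$ and $\zeta\ne1$, so they are simple and different from $0$ and $1$. It solves
\[
z(z-1)P''-m(2z-1)P'+m(m+1)P=0 .
\]
Since $P''(q_j)/P'(q_j)=\sum_{i\ne j}2/(q_j-q_i)$ at the roots, they form a zero.
\end{proof}

\section{Thin tori: gluing by the Legendre transform}

From now on $A_\sigma=D^2f_\sigma(0)$.

\begin{thm}\label{thm:thin}
Let $m\ge1$ and let $F$ be an elliptic integrand satisfying \eqref{eq:nonres}. There are $k\in\mathbb N$ and $R>0$ with the following property. Let $F_n$ be elliptic integrands converging smoothly to $F$ on $S^2$, let $T_n\to Re_1$ in $\R^2$, and let $0<d_n\to0$. Let $\Lambda_n$ be generated by
\[
(kR,0,0),\qquad(0,kR,0),\qquad(T_n,d_n).
\]
Then, for large $n$, the torus $\R^3/\Lambda_n$ contains a closed, connected, embedded $F_n$-minimal surface of genus $m+2$ and area at least $(kR)^2$.
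\end{thm}

The proof occupies the whole section. Starting from trial functions on annuli, we build necks. From the necks we build sheets, whose restrictions to the annuli are new trial functions. A fixed point of this procedure, subject to finitely many further equations, gives the surface.

\subsection{Parameters and models}

Take $k$ and $\cO$ from Lemma \ref{lem:degree}. We shall fix, in this order, a small $\eps$, a small $\delta\le\eps$ and a large $R$, all depending only on $F$ and $m$. Then we let $n\to\infty$. The symbols $O(\cdot)$ and $o(1)$ refer to this limit, and are uniform in all the unknowns. Constants $C$ multiplying $\eps$ or $\delta$ depend only on $F$ and $m$. The neck size $t=t_n\to0$ is defined by
\begin{equation}\label{eq:t}
d_n=(m+1)(\kappa_++\kappa_-)\,t\log(1/t).
\end{equation}

The necks are labelled by $j=0,\dots,m$, and their ends by $\iota=(j,\sigma)$. The finite-dimensional unknowns are the positions $q\in R\overline\cO$ and the charges $\gamma_1,\dots,\gamma_m$, with $|\gamma_j+1|\le\delta$. We set
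\[
\gamma_0=-\sum_{j\ge1}\gamma_j,\qquad\gamma_\iota=\sigma\gamma_j,\qquad q_0=0 .
\]
The reference values are $\bar\gamma_0=m$ and $\bar\gamma_j=-1$ for $j\ge1$, with $\bar\gamma_\iota=\sigma\bar\gamma_j$. The end $\iota$ will be attached to the sheet $\sigma$ at the point $q_\iota$ of $\mathbb T=\R^2/kR\Z^2$, where
\[
q_{(j,+)}=q_j,\qquad q_{(0,-)}=0,\qquad q_{(j,-)}=q_j-T_n\quad(j\ge1).
\]
On each sheet these points are at mutual distance at least a fixed multiple of $R$. We take $R$ so large that the discs of bounded radius used below around them are embedded and disjoint.

Let $f_{n,\sigma}$ be the chart expressions of $F_n$. We rescale heights and slopes by $t$ and use the operators
\[
\cN_\sigma U=t^{-1}\dv\nabla f_{n,\sigma}(t\nabla U),\qquad
\cL_\sigma H=\cof D^2f_{n,\sigma}(tw):D^2H .
\]
Their limits are $A_\sigma:D^2$ and $\cof A_\sigma:D^2$. The cofactor matrix of a Hessian is divergence free, so $\cL_\sigma$ is in divergence form too.

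The Legendre transform of a function $U(y)$ is
\[
H(w)=U(y)-w\cdot y,\qquad w=\nabla U(y),\qquad y=-\nabla H(w).
\]
The model for the end $\iota$ is $U^0_\iota=\bar\gamma_\iota\Gamma_\sigma$. Its transform is $H^0_\iota=-\bar\gamma_\iota\Gamma^*_\sigma+\mathrm{const}$. We measure radii by
\[
\rho(y)=|y|_{A_\sigma^{-1}},\qquad\rho^*(w)=|\bar\gamma_j|\kappa_\sigma/|w|_{A_\sigma},
\]
so that $\nabla U^0_\iota$ maps $\{\rho=r\}$ onto $\{\rho^*=r\}$. Note that $\{\rho^*\ge r\}$ is a \emph{disc} around $w=0$. We write $\cA(a,b)=\{a\le\rho\le b\}$ and $\cA^*(a,b)=\{a\le\rho^*\le b\}$, and we drop the index $\iota$ when possible.

We say that $U$ is \emph{$\lambda$-close} to the model on an annulus if $|D^i(U-U^0)|\le\lambda|y|^{-i}$ there for $i=1,2$. The same terminology applies to $H$. We need three facts.

\smallskip\noindent
(L1) Let $\lambda$ be small and let $U$ be $\lambda$-close on $\cA(a,b)$; a punctured disc is allowed. Then its transform is well defined and $C\lambda$-close on $\cA^*((1+C\lambda)a,(1-C\lambda)b)$. Corresponding points satisfy $|\rho/\rho^*-1|\le C\lambda$. The same holds with the roles of $U$ and $H$ exchanged. Indeed, any solution of $\nabla U(y)=w$ lies within $C\lambda|y^0|$ of $y^0=(\nabla U^0)^{-1}(w)$, and in that ball the inverse function theorem gives exactly one solution.

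\smallskip\noindent
(L2) In this situation, $\cN_\sigma U=0$ if and only if $\cL_\sigma H=0$, because $D^2H=-(D^2U)^{-1}$. The same is true for the limit operators. For solutions, let $\flux U$ and $\flux H$ be the outward fluxes of $t^{-1}\nabla f_{n,\sigma}(t\nabla U)$ and of $\cof D^2f_{n,\sigma}(tw)\nabla H$ through a curve around the origin. Then
\begin{equation}\label{eq:flux}
\flux U=-\flux H .
\end{equation}
To see this, put $f_i=\partial_if_{n,\sigma}(tw)$. The two integrands are $t^{-1}(f_1dy_2-f_2dy_1)$ and $t^{-1}(y_2df_1-y_1df_2)$, and their sum is exact. Moreover $\nabla U$ preserves the direction of winding around the origin.

\smallskip\noindent
(L3) For a family $U_s$ with transforms $H_s$, one has $\partial_sH_s(w)=(\partial_sU_s)(y)$ at corresponding points $y,w$.

\subsection{The necks}

The infinite-dimensional unknown is $v=(v_\iota)$, with $v_\iota\in C^2(\cA(3,12))$ and $\|v_\iota\|_{C^2}\le\eps$. Put $U_\iota=U^0_\iota+v_\iota$, and let $H_\iota$ be its transform on $\cA^*(4,11)$.

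Fix a smooth cutoff $\chi^*$, equal to $1$ for $\rho^*\le10$ and to $0$ for $\rho^*\ge11$. Fix a smooth even function $\psi$ of integral one, supported in $\{\rho^*\ge11\}$. Define
\begin{equation}\label{eq:S}
S_\iota=\cL_\sigma(\chi^*H_\iota)-\chi^*\cL_\sigma H_\iota+\alpha_\iota\psi,
\qquad\text{with $\alpha_\iota\in\R$ such that }\int S_\iota=-\gamma_\iota .
\end{equation}
The second derivatives of $H_\iota$ cancel in this expression. So $S_\iota$ is bounded in $C^1$, and it is supported in the disc $\{\rho^*\ge10\}$.

Let $K_\iota=\Gamma^*_\sigma*S_\iota$. For large $n$, $S_\iota$ is within $C\eps$ of $\cof A_\sigma:D^2(\chi^*H^0_\iota)$ in the supremum norm. The convolution of the latter function with $\Gamma_\sigma^*$ is $\chi^*H^0_\iota$, up to a constant. Hence
\begin{equation}\label{eq:K}
K_\iota\text{ is $C\eps$-close to $H^0_\iota$ on }\{\rho^*\le9\},\qquad
K_\iota=-\gamma_\iota\Gamma^*_\sigma+O(|w|^{-1}).
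\end{equation}

Let $\mu_j$ be the function on $S^2$, supported near the two poles, defined by
\[
\int\varphi\,\mu_j\,d\nu=\sum_\sigma\int\varphi_\sigma(tw)\,S_{(j,\sigma)}(w)\,dw .
\]
Since $\gamma_{(j,+)}+\gamma_{(j,-)}=0$, we have
\begin{equation}\label{eq:b}
\int\mu_j\,\nu\,d\nu=-t\,(b_j,0),\qquad b_j:=\sum_\sigma\int w\,S_{(j,\sigma)}(w)\,dw\in\R^2 .
\end{equation}
Fix a smooth function $\omega=\omega(\nu_3)\ge0$, supported in $\{|\nu_3|\le1/2\}$, with $\int\omega\nu_1^2\,d\nu=1$. Let $L_n$ be the operator $L$ associated with $F_n$. By \eqref{eq:b} there is a unique $h_j$, orthogonal to the linear functions, such that
\begin{equation}\label{eq:hj}
L_nh_j=\mu_j+t\,\omega\;b_j\cdot\nu' .
\end{equation}

\begin{lem}\label{lem:neck}
Let $\eps$ be small and $n$ large. There are constants $\ell_\iota=(\gamma_\iota\kappa_\sigma+o(1))\log(1/t)$, depending continuously on the unknowns, such that $\widehat H_\iota(w):=h_{j,\sigma}(tw)-\ell_\iota$ has the following properties.
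\begin{itemize}
\item[(i)] $\cL_\sigma\widehat H_\iota=S_\iota$ for $|w|\le1/t$, and $\widehat H_\iota-K_\iota\to0$ in $C^4$ on compact subsets of $\{\rho^*\le9\}$. In particular, its transform $\widehat U_\iota$ is defined and $C\eps$-close to the model on $\cA(1,8)$.
\item[(ii)] The map $tDh_j$ embeds an annulus of $S^2$ which contains the support of $\omega$, and on which $\mu_j=0$ and $\det D^2h_j<0$. The image $N_j$ is the union of a core, within distance $O(t)$ of the origin, and two ends.
\item[(iii)] The end $\iota$ is a graph over a subset of $\{\rho\le5\}$, with outer boundary over $\{\rho=5\}$. Over $\cA(1,5)$ it is the graph of $t(\ell_\iota+\widehat U_\iota)$. Its height lies between $0$ and $t\ell_\iota$, up to an error $O(t)$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\kappa_{n,\sigma}$ and $\Gamma^*_{n,\sigma}$ be given by \eqref{eq:Gamma} for the matrix $D^2f_{n,\sigma}(0)$. In the chart $\sigma$, set
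\[
\tilde h_\sigma(p)=(\Gamma^*_{n,\sigma}*S_\iota)(p/t)+\gamma_\iota\kappa_{n,\sigma}\log(1/t).
\]
This function solves the equation with coefficients frozen at $p=0$ and source $t^{-2}S_\iota(p/t)$. It satisfies $|D^2\tilde h_\sigma|\le C(t+|p|)^{-2}$ everywhere. Where $\rho^*(p/t)\le9.5$, it also satisfies
\begin{equation}\label{eq:htilde}
|D^i(\tilde h_\sigma+\gamma_\iota\Gamma^*_{n,\sigma})|\le C_i\,t\,|p|^{-1-i},\qquad i\ge0 .
\end{equation}

Cut off $\tilde h_\pm$ between $|p|=1/2$ and $|p|=1$ to get a function $\tilde h$ on $S^2$, and put $\xi=h_j-\tilde h$. The coefficients of the equation differ from the frozen ones by $O(|p|)$. Hence $|L_n\xi|\le C/(t+|p|)$ near the poles, and $L_n\xi$ is bounded elsewhere. Also $\tilde h$ is bounded in $L^1$. By \eqref{eq:CZ}, $\xi$ is bounded in $C^{0,2/3}$.

In the chart, the equation has no lower-order terms. We may therefore apply interior Schauder estimates to $\xi_\sigma-\xi_\sigma(0)$ on balls of radius comparable to $|p|$. Using \eqref{eq:htilde}, this gives
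\begin{equation}\label{eq:xi}
|D^i(\xi_\sigma-\xi_\sigma(0))|\le C|p|^{2/3-i},\qquad0\le i\le4,
\end{equation}
wherever $\rho^*(p/t)\le9$ and $|p|\le1/4$. With
\[
\ell_\iota=\gamma_\iota\kappa_{n,\sigma}\log(1/t)+\xi_\sigma(0),
\]
statement (i) follows from \eqref{eq:xi}, \eqref{eq:K} and (L1).

The same estimates give a small $p_0>0$, independent of $n$, such that (L1) applies to $\widehat H_\iota$ on the whole region $\{\rho^*\le9,\ t|w|\le2p_0\}$. By \eqref{eq:chart}, the part $|p|\le p_0$ of this region is mapped injectively by $tDh_j$ onto a graph, and $\det D^2h_j<0$ on it. We truncate this graph at $\rho=5$ and call it the end $\iota$. The core is the image of the part of the sphere where $|p|\ge p_0$ in both charts, including the equator. By \eqref{eq:chart}, \eqref{eq:htilde} and \eqref{eq:xi}, the height on the end is
\begin{equation}\label{eq:height}
x_3=t\big(\gamma_\iota\kappa_{n,\sigma}\log(1/|p|)+O(1)\big).
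\end{equation}
Since $|p|$ is at least a fixed multiple of $t$, this proves (iii).

For (ii), consider any sequence of unknowns with $n\to\infty$. Along a subsequence, $h_j$ converges smoothly on compact subsets of $S^2\setminus\{\pm e_3\}$ to a solution $h$ of $Lh=0$. We may assume that $\gamma_j$ converges too, necessarily to a nonzero limit. Then $h(-\sigma p,\sigma)=-\gamma_j\Gamma^*_\sigma(p)+O(1)$ as $p\to0$, for both signs $\sigma$. So Lemma \ref{lem:cat} applies to $h$. On any fixed compact subset of $S^2\setminus\{\pm e_3\}$, it follows that $Dh_j$ is eventually a bounded embedding with $\det D^2h_j<0$.

The two ends have opposite values of $\gamma_\iota$. By \eqref{eq:height} we can therefore fix $p_1<p_0$ so small that a point with $|p|\le p_1$ shares its height only with points of the same end. Such a point is not a double point, since the end is a graph. The remaining points lie in a fixed compact set, where injectivity has just been proved.
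\end{proof}

\subsection{The sheets}

Fix a smooth cutoff $\chi$, equal to $0$ for $\rho\le1$ and to $1$ for $\rho\ge2$. On the disc $\{\rho\le8\}$, let
\[
s_\iota=\cN_\sigma(\chi\widehat U_\iota).
\]
By (L2), $\widehat U_\iota$ solves $\cN_\sigma\widehat U_\iota=0$. So $s_\iota$ is supported in $\cA(1,2)$, and it is bounded in $C^1$. By \eqref{eq:flux} and \eqref{eq:S},
\begin{equation}\label{eq:ints}
\int s_\iota=\flux\widehat U_\iota=-\flux\widehat H_\iota=\gamma_\iota .
\end{equation}
The charges on each sheet add up to zero. We can thus solve
\begin{equation}\label{eq:Z}
\cN_\sigma Z_\sigma=\sum_{j=0}^ms_{(j,\sigma)}(\,\cdot-q_{(j,\sigma)})\quad\text{on }\mathbb T,\qquad\int_{\mathbb T}Z_\sigma=0 .
\end{equation}
Indeed, the nonlinear map $\cN_\sigma-A_\sigma:D^2$ takes values of mean zero. On bounded subsets of $C^{2,1/2}(\mathbb T)$, its Lipschitz constant as a map into $C^{0,1/2}(\mathbb T)$ tends to zero. The contraction principle gives a solution that is bounded in $C^{2,1/2}$, depends continuously on the unknowns, and is within $o(1)$ of the solution of the linear equation.

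\begin{lem}\label{lem:sheet}
Let $W_\sigma=\sum_j\gamma_{(j,\sigma)}G^{kR}_\sigma(\,\cdot-q_{(j,\sigma)})$. Outside the discs $q_\iota+\{\rho<2\}$, we have $Z_\sigma=W_\sigma+\mathrm{const}+o(1)$ in $C^2$.
\end{lem}

\begin{proof}
Let $U^K_\iota$ be the transform of $K_\iota$. By \eqref{eq:K}, (L1) and (L2), it solves $A_\sigma:D^2U^K_\iota=0$ on $\{0<\rho\le8\}$, and $U^K_\iota-\gamma_\iota\Gamma_\sigma$ is bounded. This difference thus extends smoothly to the origin. Consequently
\[
W_\sigma-\sum_j\big((1-\chi)U^K_{(j,\sigma)}\big)(\,\cdot-q_{(j,\sigma)})
\]
is smooth on $\mathbb T$. Its image under $A_\sigma:D^2$ is the sum of the translates of $A_\sigma:D^2(\chi U^K_\iota)$. By Lemma \ref{lem:neck}(i), these sources differ from the $s_\iota$ by $o(1)$ in $C^1$. The lemma follows from the Schauder estimate on $\mathbb T$.
\end{proof}

Note that $W_\sigma$ does not depend on $v$. Define $v'_\iota$ on $\cA(3,12)$ as $Z_\sigma(q_\iota+\cdot)-U^0_\iota$ minus its mean value. Define $v^\infty_\iota(\gamma,q)$ in the same way from $W_\sigma$, with $T_n$ replaced by its limit $Re_1$. Then $v'$ is bounded in $C^{2,1/2}$, and
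\begin{equation}\label{eq:vprime}
v'=v^\infty(\gamma,q)+o(1)\quad\text{in }C^2 .
\end{equation}
For $T_n=Re_1$, write $W_\sigma(q_\iota+y)=\gamma_\iota\Gamma_\sigma(y)+V_\iota(y)$ on $\{\rho\le12\}$. The function $V_\iota$ is smooth, and by scaling its first and second derivatives are bounded by a constant times $1/R$. We fix $\delta$ and $R$ so that $\|v^\infty_\iota\|_{C^2}\le\eps/2$, and so that $\gamma_\iota\Gamma_\sigma+V_\iota$ is $\eps$-close to the model on $\{0<\rho\le12\}$.

\subsection{Solving the matching equations}

Let $c_\iota=O(1)$ be the mean value of $Z_\sigma(q_\iota+\cdot)-\widehat U_\iota$ over $\cA(3,7)$, and set
\begin{equation}\label{eq:B}
B_j=(\ell_{(j,+)}-c_{(j,+)})-(\ell_{(j,-)}-c_{(j,-)})=\big(\gamma_j(\kappa_++\kappa_-)+o(1)\big)\log(1/t).
\end{equation}
The number $tB_j$ is the signed height of the $j$-th neck.

\begin{lem}\label{lem:zero}
For large $n$ there are $v,\gamma,q$ such that
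\begin{equation}\label{eq:system}
v=v',\qquad t(B_0-B_j)=d_n,\qquad b_j=0\qquad(j=1,\dots,m).
\end{equation}
\end{lem}

\begin{proof}
Let $\mathcal U$ be the open set given by $\|v_\iota\|_{C^2}<\eps$, $|\gamma_j+1|<\delta$ and $q\in R\cO$. On $\overline{\mathcal U}$ consider
\[
\Psi_n=\Big(v-v',\ \Big((m+1)\Big(\frac{t(B_0-B_j)}{d_n}-1\Big)\Big)_{j\ge1},\ (b_j)_{j\ge1}\Big).
\]
This is a continuous compact perturbation of the identity. By \eqref{eq:vprime}, \eqref{eq:B} and \eqref{eq:t}, it converges uniformly to
\[
\Psi_\infty=\Big(v-v^\infty(\gamma,q),\ (\gamma_0-\gamma_j-m-1)_{j\ge1},\ (b^\infty_j(v))_{j\ge1}\Big).
\]
Here $b_j^\infty$ is defined by \eqref{eq:S} and \eqref{eq:b}, with $\cof A_\sigma:D^2$ in place of $\cL_\sigma$. The term $\alpha_\iota\psi$ does not contribute to it, because $\psi$ is even. The second component of $\Psi_\infty$ is an invertible affine function of $\gamma$, and it vanishes at $\bar\gamma$.

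We compute $b^\infty_j$ at $v=v^\infty(\gamma,q)$. In this case $H_\iota$ extends to the transform of $\gamma_\iota\Gamma_\sigma+V_\iota+\mathrm{const}$ on the punctured disc. This extension is annihilated by $\cof A_\sigma:D^2$. Put $w_\iota=\nabla V_\iota(0)$. Adding $w_\iota\cdot y$ to a function translates its transform by $w_\iota$. By (L3), the rest of $V_\iota-V_\iota(0)$, which is $O(|y|^2)$, changes the transform by $O(|w|^{-2})$. Hence
\[
H_\iota(w)=-\gamma_\iota\Gamma^*_\sigma(w-w_\iota)+\mathrm{const}+O(|w|^{-2})\qquad(w\to\infty).
\]
By Green's formula, the first moment of $\cof A_\sigma:D^2(\chi^*H_\iota)$ is $-\gamma_\iota w_\iota$. So $b_j^\infty=-\gamma_j(w_{(j,+)}-w_{(j,-)})$. The regular part of the Green function is even, so its gradient vanishes at the origin. For $\gamma=\bar\gamma$ we obtain
\[
b_j^\infty\big(v^\infty(\bar\gamma,q)\big)=R^{-1}\Phi^k_j(q/R),\qquad j=1,\dots,m .
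\]

In particular $\Psi_\infty$ has no zero on $\partial\mathcal U$. Being a compact perturbation of the identity, it is bounded away from zero there. We now deform it by linear homotopies of the arguments. First replace $v$ by $v^\infty(\gamma,q)$ in the last component. Then replace $\gamma$ by $\bar\gamma$ in that component. Finally replace $v^\infty$ by $0$ in the first component. No zero reaches $\partial\mathcal U$, and the final map is a product. Thus, for large $n$, the Leray--Schauder degree of $\Psi_n$ is $\pm\deg(\Phi^k,\cO,0)$. This is not zero, by Lemma \ref{lem:degree}.
\end{proof}

It is not obvious from \eqref{eq:system} that necks and sheets fit together. This is where the two maximum principles enter.

\begin{lem}\label{lem:match}
At a solution of \eqref{eq:system}, $Z_\sigma(q_\iota+\cdot)=\widehat U_\iota+c_\iota$ on $\cA(3,7)$ for every end $\iota$.
\end{lem}

\begin{proof}
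Since $v=v'$, there is a constant $a$ such that $U_\iota=Z_\sigma(q_\iota+\cdot)+a$ on $\cA(3,12)$. Define
\[
E=Z_\sigma(q_\iota+\cdot)+a-\chi\widehat U_\iota\ \text{ on }\{\rho\le8\},\qquad
E^*=\chi^*H_\iota-\widehat H_\iota\ \text{ on }\{\rho^*\ge4\}.
\]
By \eqref{eq:Z}, $E$ is the difference of two functions with the same image under $\cN_\sigma$. It therefore solves a linear uniformly elliptic equation in divergence form on the disc, without lower-order terms.

Next, \eqref{eq:Z} and \eqref{eq:ints} show that $\cN_\sigma U_\iota=0$ and $\flux U_\iota=\gamma_\iota$. By (L2), $\cL_\sigma H_\iota=0$ and $\flux H_\iota=-\gamma_\iota$. Hence $\alpha_\iota=0$ in \eqref{eq:S}, and $\cL_\sigma E^*=0$ on the disc $\{\rho^*\ge4\}$.

We have $E=U_\iota-\widehat U_\iota$ on $\cA(3,8)$ and $E^*=H_\iota-\widehat H_\iota$ on $\cA^*(4,9)$. Apply (L1) and (L3) to the segment joining $\widehat U_\iota$ to $U_\iota$. They show that each value of $E^*$ on $\{\rho^*=5\}$ is an average of values of $E$ on $\cA(4,6)$. Apply them also to the segment joining $\widehat H_\iota$ to $H_\iota$. They show that each value of $E$ on $\{\rho=7\}$ is an average of values of $E^*$ on $\cA^*(6,8)$. The maximum principle on each of the two discs now gives
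\[
\max_{\rho\le7}E=\max_{\rho=7}E\le\max_{\cA^*(6,8)}E^*\le\max_{\rho^*=5}E^*\le\max_{\cA(4,6)}E .
\]
So $E$ attains its maximum over $\{\rho\le7\}$ at an interior point, and it is constant there. The value of the constant is fixed by the definition of $c_\iota$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:thin}]
Take a solution of \eqref{eq:system}. Let $\Sigma_+$ be the graph of $tZ_+$, oriented upwards. Let $\Sigma_-$ be the graph of $tZ_--tB_0$, oriented downwards. From each sheet remove the parts lying over the discs $q_\iota+\{\rho<5\}$. Translate $N_j$ by $(q_j,z_j)$, where $z_j=t(c_{(j,+)}-\ell_{(j,+)})$.

By Lemmas \ref{lem:neck}(iii) and \ref{lem:match}, the $+$ end of every neck continues smoothly into $\Sigma_+$. Over $q_j+y$, with $y\in\cA(3,5)$, the $-$ end of the $j$-th neck has height $tZ_-(q_{(j,-)}+y)-tB_j$. It therefore continues into $\Sigma_-$ if $j=0$. If $j\ge1$ it continues into $\Sigma_-+(T_n,d_n)$, because $-tB_j=-tB_0+d_n$. The orientations agree.

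We obtain a closed, connected, oriented immersed surface $\Sigma$ in $\R^3/\Lambda_n$. It consists of two tori joined by $m+1$ necks, so its genus is $m+2$. For large $R$, the two sheets alone have area at least $(kR)^2$.

We check minimality. The sheets are $F_n$-minimal by \eqref{eq:Z}. The necks with $j\ge1$ are $F_n$-minimal by \eqref{eq:hj}, since $b_j=0$. The energy of the closed surface $\Sigma$ is invariant under translations, so $\int_\Sigma H_{F_n}\nu\,dA=0$. Only the neck $j=0$ contributes to this integral. Its support function is $th_0$ plus a linear function, and $\det D^2h_0<0$. Thus \eqref{eq:HL} and \eqref{eq:hj} give
\[
0=-t^2\int\omega\,(b_0\cdot\nu')\,\nu\,d\nu=-t^2(b_0,0).
\]
Hence $b_0=0$, and $\Sigma$ is $F_n$-minimal everywhere.

It remains to check that $\Sigma$ is embedded. Lift it to $\mathbb T\times\R$. Each sheet lies within $O(t)$ of a horizontal level. By \eqref{eq:B}, consecutive levels are separated by $tB_0$ or by $-tB_1$, and both are at least a positive multiple of $t\log(1/t)$. So the sheets are disjoint.

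By Lemma \ref{lem:neck}, each neck is embedded and lies between two consecutive levels, up to $O(t)$. Its core is at distance comparable to $t\log(1/t)$ from both levels. Consequently, the points of a neck within $O(t)$ of the level of a sheet belong to the end attached to that sheet, and lie over the corresponding removed disc. A neck therefore meets the sheets only along its boundary. Two necks in adjacent layers could only meet within $O(t)$ of their common level, where they lie over disjoint discs. Two necks in the same layer lie in disjoint vertical cylinders. Necks in layers further apart have disjoint ranges of heights. So $\Sigma$ is embedded.
\end{proof}

\section{Arbitrary lattices}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $M$ be a linear map with $\det M>0$. It acts on area vectors by $\cof M$. Hence $M\Sigma$ is $F$-minimal if and only if $\Sigma$ is minimal for the elliptic integrand $F\circ\cof M$. We may thus assume that $\Lambda=\Z^3$.

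We first choose the plane of the sheets. Both $D^2F(\nu)$ and $D^2F(-\nu)$ are positive quadratic forms on $\R^3/\R\nu$. Let $r(\nu)$ be the ratio of their determinants. This ratio is unaffected by linear changes of coordinates. It is continuous and satisfies $r(-\nu)=1/r(\nu)$, so it equals $1$ somewhere on $S^2$. Directions of primitive integer vectors are dense, and $SL_3(\Z)$ acts transitively on these vectors. After a further linear change preserving $\Z^3$, we may therefore assume that $r(e_3)$ is as close to $1$ as we wish. Since $r(e_3)=(\kappa_-/\kappa_+)^2$, condition \eqref{eq:nonres} then holds for $m=g-2$.

Let $k$ and $R$ be given by Theorem \ref{thm:thin}. For $n\ge1$, the vectors
\[
a_1=(kn-1,k,0),\qquad a_2=(0,kn,1),\qquad a_3=(n,1,0)
\]
have determinant $1$, so they form a basis of $\Z^3$. Let $M_n$ be the matrix with columns $a_1/(kn)$, $a_2/(kn)$ and $e_3$. Then $M_n\to I$. The map $(R/n)M_n^{-1}$ sends $a_1$ to $(kR,0,0)$ and $a_2$ to $(0,kR,0)$. It sends $a_3$ to a vector $(T_n,d_n)$ converging to $(R,0,0)$. Its determinant is positive for large $n$, so $d_n>0$.

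Apply Theorem \ref{thm:thin} with $F_n=F\circ\cof M_n$, and map the resulting surfaces back by $(n/R)M_n$. We get closed, connected, embedded $F$-minimal surfaces of genus $g$ in $\R^3/\Z^3$. Their areas are at least $(1-o(1))k^2n^2$.
\end{proof}

\subsection{Two examples}

If $F$ is even, then $A_+=A_-$ and \eqref{eq:nonres} holds for every plane and every genus. In linear coordinates where $A_\pm$ are multiples of the identity, the planar balancing equations are the classical ones. The proof of Lemma \ref{lem:degree} gives the solution
\[
q_j=\frac12+\frac i2\cot\frac{\pi j}{m+1},\qquad j=1,\dots,m .
\]
Thus, at leading order, the anisotropy changes the shape of the necks but not the equations for their positions.

This is no longer so when the two sides of the interface differ. Take $F(\nu)=|\nu|+\beta\nu_3^3/|\nu|^2$ with $\beta>0$ small. Then $A_\pm=(1\mp2\beta)I$. In genus three, the planar equation $\kappa_+/q+\kappa_-/(q-1)=0$ gives $q=\frac12+\beta$, so the second neck is displaced from the midpoint. For horizontal sheets, \eqref{eq:nonres} holds only when $2m\beta<1$. On the other hand, $r(\nu)=1$ whenever $\nu_3=0$. For large genus, the construction can therefore be carried out with nearly vertical sheets.

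\end{document}
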